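\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=26mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{result}[theorem]{Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\hk}{\widehat\kappa}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\pr}{pr}
\title[Gromov hyperbolicity and finite type beyond $\C$-convexity]{Gromov hyperbolicity, finite type, and subellipticity\\ beyond $\C$-convex domains}
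\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Sarkar proved that on a smoothly bounded $\C$-convex domain, Gromov hyperbolicity of the Kobayashi distance is equivalent to finite type and to a subelliptic estimate for the $\bar\partial$-Neumann problem. We study what remains when convexity is removed. On an arbitrary smoothly bounded domain, we prove that hyperbolicity forces finite type at every boundary point where the Kobayashi distance grows logarithmically along the normal. Together with a new local criterion for hyperbolicity, this extends the equivalence to all locally $\C$-convexifiable domains. It also shows that a smoothly bounded pseudoconvex domain in $\C^2$ has finite type if and only if its Kobayashi distance is hyperbolic and has logarithmic growth. The growth condition cannot be omitted. In every dimension $n\ge2$ we construct a smoothly bounded pseudoconvex domain of infinite type whose Kobayashi distance is complete and Gromov hyperbolic.
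\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\Subset\C^n$, $n\ge2$, be a pseudoconvex domain with $C^\infty$ boundary, and let $k$ be its Kobayashi distance. This article concerns the following conditions.
\begin{enumerate}[label=(\roman*)]
\item $(\Omega,k)$ is Gromov hyperbolic.
\item Every point of $\partial\Omega$ has finite D'Angelo type.
\item The $\bar\partial$-Neumann problem on $(0,1)$-forms satisfies a subelliptic estimate.
\end{enumerate}
Conditions (ii) and (iii) are always equivalent, by Catlin's theorems \cite{Cat83,Cat87}. Zimmer \cite{Zim16} proved that (i) and (ii) are equivalent for convex domains, and Sarkar \cite[Theorem~1.1]{Sar26} extended the equivalence to $\C$-convex domains. Edigarian \cite{Edi26a} then found a real-analytic domain in $\C^3$ for which (ii) holds and (i) fails.

This leaves the implication (i)$\Rightarrow$(ii), which as far as we know was undecided even in $\C^2$. We prove it under a weak growth condition on $k$, with no convexity of any kind, and we show that it is false without that condition.

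\subsection{The main theorems}
We begin with the definitions. A metric space $(X,d)$ is \emph{Gromov hyperbolic} if there is $\delta_0$ such that, for any four points, the two largest of the sums
\[
 d(x_1,x_2)+d(x_3,x_4),\qquad d(x_1,x_3)+d(x_2,x_4),\qquad d(x_1,x_4)+d(x_2,x_3)
\]
differ by at most $2\delta_0$. For geodesic spaces this is equivalent to the thinness of triangles and is invariant under quasi-isometries \cite[Chapter~III.H]{BH99}. If $\rho$ is a defining function, the \emph{type} of $p\in\partial\Omega$ is the supremum of $\ord_0(\rho\circ\gamma)/\ord_0(\gamma-p)$ over nonconstant holomorphic curve germs $\gamma$ through $p$.

Fix $o\in\Omega$, let $\nu$ be the outward unit normal, and put
\[
 \lambda_\Omega(p)=\limsup_{t\downarrow0}\frac{k(o,p-t\nu(p))}{\log(1/t)},\qquad p\in\partial\Omega.
\]
This number is finite and does not depend on $o$. Our first theorem is pointwise. It assumes neither pseudoconvexity nor completeness.

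\begin{theorem}[Hyperbolicity and finite type without convexity]\label{thm:type}
Let $\Omega\Subset\C^n$ be a domain with $C^\infty$ boundary such that $(\Omega,k)$ is Gromov hyperbolic. Then every $p\in\partial\Omega$ with $\lambda_\Omega(p)>0$ has finite type.
\end{theorem}

A domain is \emph{$\C$-convex} if its nonempty intersections with complex lines are connected and simply connected. We call $\Omega$ \emph{$\C$-convexifiable at $p\in\partial\Omega$} if some biholomorphism of a neighborhood $\mathcal U$ of $p$ maps $\mathcal U\cap\Omega$ onto a $\C$-convex domain. This holds at all boundary points of $\C$-convex domains and of locally convexifiable domains, and at all strongly pseudoconvex points. The second theorem contains the equivalence in \cite[Theorem~1.1]{Sar26}.

\begin{theorem}[The three conditions]\label{thm:equiv}
Let $\Omega\Subset\C^n$, $n\ge2$, be pseudoconvex with $C^\infty$ boundary.
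\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\Omega$ is $\C$-convexifiable at every boundary point, then \textup{(i)}, \textup{(ii)} and \textup{(iii)} are equivalent.
\item If the Levi form has corank at most one everywhere, as it does when $n=2$, then \textup{(ii)} and \textup{(iii)} hold if and only if \textup{(i)} holds and $\lambda_\Omega>0$ on $\partial\Omega$.
\end{enumerate}
\end{theorem}

One would like to delete the hypothesis on $\lambda_\Omega$ from both theorems. The third theorem shows that this is impossible in every dimension.

\begin{theorem}[A hyperbolic domain of infinite type]\label{thm:example}
For every $n\ge2$ there is a pseudoconvex domain $\Omega\Subset\C^n$ with $C^\infty$ boundary such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $(\Omega,k)$ is complete and Gromov hyperbolic;
\item $\partial\Omega$ is strongly pseudoconvex outside a sphere $\Sigma$ of dimension $2n-3$;
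\item at each point of $\Sigma$ the Levi form has corank one and the type is infinite.
\end{enumerate}
In particular, no subelliptic estimate holds on $(0,1)$-forms on $\Omega$.
\end{theorem}

Together with \cite{Edi26a}, this shows that for $n=3$ neither of (i) and (ii) implies the other. For $n=2$ it shows that the converse of Fiacchi's theorem \cite{Fia22}, which states that (ii) implies (i), is false.

\begin{remark}
Two matters are not settled here. We do not improve the range of subelliptic gains found in \cite{Sar26}. We also do not know whether finite type implies $\lambda_\Omega>0$ in general when the Levi corank exceeds one. The best general lower bound for $k(o,p-t\nu(p))$ known to us has order $(\log\log(1/t))^2$ \cite{Edi26b}.
\end{remark}

\subsection{The inward flow}
All three proofs use the flow of a vector field pointing into $\Omega$. This flow is uniformly Lipschitz for $k$ on every smoothly bounded domain.

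For Theorem~\ref{thm:type}, hyperbolicity shows that whenever the normal line makes definite progress, the flow maps a large Kobayashi ball into a ball of fixed radius. The Schwarz lemma turns this into a contraction of Euclidean radii. The growth condition makes the contraction occur at a positive proportion of all scales.

In the other direction, $k$ is hyperbolic if each point can be moved along the flow, through a bounded Kobayashi distance, to a point where the infinitesimal metric is much smaller (Theorem~\ref{thm:criterion}). Near a point of infinite type, such a move must multiply the boundary distance by an unbounded factor. In the example this is made possible by many deep and very narrow wells dug into a flat boundary. A path crosses to the center of a nearby well, where it is far from the boundary, moves inward there at bounded cost, and crosses back. The profile of the wells is chosen so that the criterion also holds inside them, uniformly in their depth.

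\subsection{Relation to earlier work}
The implication (ii)$\Rightarrow$(i) is due to Balogh and Bonk \cite{BB00} for strongly pseudoconvex domains, to Zimmer \cite{Zim16} for locally convexifiable domains, to Fiacchi \cite{Fia22} in $\C^2$, and to Zhang \cite{Zha22} in Levi corank one; see also Guo--Wang \cite{GW26}. Analytic discs and points of infinite type were shown to obstruct hyperbolicity in \cite{GS18,NTT16,Zim16,Zim17,BGNT24,Sar26} under convexity or $\C$-convexity, and worm domains were treated in \cite{ADF23}. The earlier hyperbolic domains with degenerate boundary known to us are either not pseudoconvex \cite{NTT16} or not smooth \cite{Zim17}.

Theorem~\ref{thm:criterion} is modeled on the expanding-collar theorem of Wang and Zimmer \cite{WZ24}. Their theorem requires the normal direction to have length comparable to the reciprocal of the boundary distance. That requirement is incompatible with our example, and our criterion dispenses with it. From \cite{Sar26} we take two arguments: pushing a curve of high contact into the domain to bound the type, and the finite-jet comparison in Lemma~\ref{lem:cconvex}. The use of subharmonic test functions to confine discs goes back to Sibony \cite{Sib81}. Discs with an unusually large normal derivative were used by Forn\ae ss and Lee \cite{FL09}, and by Edigarian \cite{Edi26b} for a smooth pseudoconvex domain with incomplete Kobayashi distance. Their constructions use singular curves in $\C^3$.

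\subsection{Plan of the paper}
Part~\ref{part:general} treats general domains. Section~\ref{sec:flow} collects the properties of inward flows, Section~\ref{sec:type} proves Theorem~\ref{thm:type}, and Section~\ref{sec:criterion} proves the criterion and Theorem~\ref{thm:equiv}. In Part~\ref{part:example}, the example is built in Section~\ref{sec:construction} and analyzed in Section~\ref{sec:discs}.

\part{General domains}\label{part:general}

\section{Inward flows and the Kobayashi metric}\label{sec:flow}
In this section, we fix notation and show that inward flows are Lipschitz for $k$. Throughout Part~\ref{part:general}, $\Omega\Subset\C^n$ has $C^\infty$ boundary, $\rho$ is a defining function, and $\delta(x)=\dist(x,\partial\Omega)$. We write $B(x,r)$ for open Euclidean balls and discs, $B_k(x,r)$ for open Kobayashi balls, $\D_r=B(0,r)\subset\C$ and $\D=\D_1$. A \emph{disc centered at $x$} is a holomorphic map $f:\D\to\Omega$ with $f(0)=x$.

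Let $\kappa$ be the Kobayashi--Royden metric, normalized by $\kappa_\D(0;v)=|v|$, and let
\[
 \hk(x;v)=\inf\Bigl\{\sum\kappa(x;v_i):\sum v_i=v\Bigr\}
\]
be the largest norm below it. The distance $k$ is the integrated distance of $\kappa$ \cite{Roy71}, and also of $\hk$ \cite{Kob90}. If $A$ is real linear and $\kappa(y;Av)\le c\kappa(x;v)$ for all $v$, then the same inequality holds for $\hk$. We have
\begin{equation}\label{eq:basic}
 |v|/\diam\Omega\le\hk(x;v)\le\kappa(x;v)\le|v|/\delta(x).
\end{equation}
Every disc satisfies $|f(\zeta)-f(0)|\le|\zeta|\diam\Omega$. Hence, for open sets $\mathcal U'\Subset\mathcal U$,
\begin{equation}\label{eq:local}
 \kappa\le\kappa_{\Omega\cap\mathcal U}\le C\kappa\qquad\text{on }\Omega\cap\mathcal U'.
\end{equation}

An \emph{inward field} is a smooth compactly supported vector field $V$ on $\C^n$ with $d\rho(V)<0$ on $\partial\Omega$. Let $\Phi_t$ be its flow. Transversality and compactness give
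\begin{equation}\label{eq:depth}
 \delta(\Phi_tx)\ge c(\delta(x)+t),\qquad x\in\overline\Omega,\quad0\le t\le2.
\end{equation}
Since $\Phi_tx-x=tV(x)+O(t^2)$, there is $r_*>0$ such that
\begin{equation}\label{eq:push}
 \rho(y+\Phi_tx-x)\le\rho(y)-ct\qquad\text{if }\delta(x),\ |y-x|,\ t\le r_*.
\end{equation}
Since $|d\Phi_tv-v|\le Ct|v|$, \eqref{eq:basic} and \eqref{eq:depth} give
\begin{equation}\label{eq:error}
 \hk(\Phi_tx;d\Phi_tv)\le\hk(\Phi_tx;v)+C|v|.
\end{equation}
For small $t$, the last two estimates also hold in any local holomorphic coordinates near a boundary point.

\begin{lemma}\label{lem:flow}
There is $L\ge1$ such that, for $x,y\in\Omega$ and $s,t\in(0,2]$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\hk(\Phi_tx;d\Phi_tv)\le L\hk(x;v)$, and hence $k(\Phi_tx,\Phi_ty)\le Lk(x,y)$;
\item $k(x,\Phi_tx)\le L\log(1+t/\delta(x))$ and $k(\Phi_sx,\Phi_tx)\le L|\log(t/s)|$, the latter also for $x\in\partial\Omega$;
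\item $|x-y|\le e^{Lt}|\Phi_tx-\Phi_ty|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\delta(x),t\le r_*$. Restrict a disc centered at $x$ to a fixed smaller disc and translate it by $\Phi_tx-x$. By \eqref{eq:push} it stays in $\Omega$, so $\kappa(\Phi_tx;v)\le C\kappa(x;v)$. Now \eqref{eq:error} and \eqref{eq:basic} give (a). For the remaining $x$ and $t$, the point $\Phi_tx$ lies in a fixed compact subset of $\Omega$, and (a) follows from \eqref{eq:basic}. Part (b) follows by integrating \eqref{eq:basic} along an orbit and using \eqref{eq:depth}. Part (c) is Gronwall's inequality.
\end{proof}

\section{From Gromov hyperbolicity to finite type}\label{sec:type}
In this section, we prove Theorem~\ref{thm:type}. We need one fact about hyperbolic spaces: two long efficient paths with nearby endpoints come close to each other. What matters is that the bound $R$ does not depend on $A$.

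\begin{lemma}\label{lem:meet}
Let $(X,d)$ be Gromov hyperbolic with constant $\delta_0\ge1$, let $0<c\le L$, and put $R=24\delta_0L/c$. Given $A\ge0$, the following holds for all sufficiently large $T$. If $\gamma_1,\gamma_2:[0,T]\to X$ are $L$-Lipschitz and
\[
 d(\gamma_1(0),\gamma_2(0))\le A,\quad d(\gamma_1(T),\gamma_2(T))\le A,\quad d(\gamma_1(0),\gamma_1(T))\ge cT-A,
\]
then $d(\gamma_1(u),\gamma_2(u'))\le R$ for some $u,u'$.
\end{lemma}
\begin{proof}
Put $a=\gamma_1(0)$ and $b=\gamma_1(T)$, and define the $1$-Lipschitz functions
\[
 \pr(y)=\tfrac12\bigl(d(y,a)-d(y,b)\bigr),\qquad e(y)=\tfrac12\bigl(d(y,a)+d(y,b)-d(a,b)\bigr).
\]
The four-point condition for $a,b,y,y'$ says that the two largest of the numbers
\begin{equation}\label{eq:four}
 d(y,y'),\qquad e(y)+e(y')\pm|\pr(y)-\pr(y')|
\end{equation}
differ by at most $2\delta_0$.

Let $R_0=R/6\ge4\delta_0$. Cut each path into at most $LT/R_0+1$ arcs of diameter at most $R_0$, and call an arc \emph{far} if $e\ge R_0$ on it. For $y,y'$ on a far arc, $d(y,y')\le e(y)+e(y')-R_0$, so \eqref{eq:four} forces $|\pr(y)-\pr(y')|\le\delta_0$. The images under $\pr$ of all far arcs therefore have total length at most $cT/2+2\delta_0$.

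The images of the two paths share an interval of length at least $cT-3A$. For large $T$ we can thus find $y\in\gamma_1$ and $y'\in\gamma_2$, on arcs that are not far, with $\pr(y)=\pr(y')$. Then $e(y),e(y')<2R_0$, and \eqref{eq:four} gives $d(y,y')\le4R_0+2\delta_0\le R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Choose an inward field equal to the gradient of $\delta$ near the boundary, and put $p_t=\Phi_tp$. Then $p_t=p-t\nu(p)$ for $0<t\le t_0$, where $t_0\le1$. Fix $c>0$ with $2c<\lambda_\Omega(p)$; by Lemma~\ref{lem:flow}(b), $c\le L$. Take $R$ from Lemma~\ref{lem:meet}, and set
\[
 R'=LR+3L,\qquad N=R'+1,\qquad A=LN+2L.
\]
Fix $T\ge1$ for which that lemma applies. Call $t\le t_0$ \emph{good} if $k(p_t,p_{te^{-T}})\ge cT$. We shall estimate
\[
 E(t)=\sup\{|y-p_t|:y\in B_k(p_t,N)\}.
\]

\emph{Step 1. If $t$ is good and $0<s\le te^{-T}$, then $\Phi_{t-s}$ maps $B_k(p_s,N)$ into $B_k(p_t,R')$.}
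For $y\in B_k(p_s,N)$ consider the paths
\[
 \gamma_1(u)=\Phi_{te^{u-T}}p_s,\qquad\gamma_2(u)=\Phi_{te^{u-T}}y,\qquad0\le u\le T.
\]
By Lemma~\ref{lem:flow}, they are $L$-Lipschitz and stay within $LN$ of each other. The endpoints of $\gamma_1$ are within $L$ of $p_{te^{-T}}$ and $p_t$. Lemma~\ref{lem:meet} gives $t',t''\in(0,t]$ with $k(\Phi_{t'}p_s,\Phi_{t''}y)\le R$. Apply $\Phi_t$. The times $t+t'$, $t+t''$ and $t-s$ all lie in $[t/2,2t]$, so
\[
 k(p_t,\Phi_{t-s}y)=k(\Phi_{t-s}p_s,\Phi_{t-s}y)\le LR+2L\log4<R'.
\]

\emph{Step 2. If $y\in B_k(p_t,R')$, then $|y-p_t|\le\theta E(t)$, where $\theta=\tanh(2R')<1$.}
A disc centered at a point of $B_k(p_t,R')$ maps $\D_{1/2}$ into $B_k(p_t,N)$, and hence into the Euclidean ball $B=B(p_t,E(t))$. Thus $\kappa_B\le2\kappa$ on $B_k(p_t,R')$. Integrating along a path of length less than $R'$ from $p_t$ to $y$ gives $k_B(p_t,y)\le2R'$, which is the claim.

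\emph{Step 3. A power bound.}
Steps 1 and 2 and Lemma~\ref{lem:flow}(c) give
\begin{equation}\label{eq:contract}
 E(s)\le e^{Lt}\theta E(t)\qquad\text{if $t$ is good and }s\le te^{-T}.
\end{equation}
Put $t_j=t_0e^{-jT}$. Since $\lambda_\Omega(p)>2c$, Lemma~\ref{lem:flow}(b) shows that $k(p_{t_0},p_{t_J})\ge2cJT$ for infinitely many $J$. Each $k(p_{t_j},p_{t_{j+1}})$ is at most $LT$. So, for such $J$, at least $cJ/L$ of the numbers $t_0,\dots,t_{J-1}$ are good. Apply \eqref{eq:contract} from each of them to the next good one, and from the last to $t_J$. As $\sum t_j<\infty$ and $E\le\diam\Omega$, we obtain
\begin{equation}\label{eq:power}
 E(t_J)\le Ct_J^{\alpha},\qquad\alpha=\frac{c\log(1/\theta)}{LT}>0,
\end{equation}
for infinitely many $J$.

\emph{Step 4. The type.}
Let $\gamma$ be a curve germ through $p$ of multiplicity $\mu$ with $\rho\circ\gamma=O(|\zeta|^m)$. If $c'>0$ is small, then for all small $t$ the map
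\[
 f(\zeta)=\gamma(c't^{1/m}\zeta)-t\nu(p)
\]
is a disc centered at $p_t$. Since $k(f(0),f(1/2))<N$, we get $E(t)\ge|f(1/2)-f(0)|\ge c''t^{\mu/m}$. Comparison with \eqref{eq:power} gives $m/\mu\le1/\alpha$. Hence the type of $p$ is at most $1/\alpha$.
\end{proof}

\section{A local criterion for Gromov hyperbolicity}\label{sec:criterion}
In this section, we prove a sufficient condition for hyperbolicity that can be checked near each boundary point separately. We then deduce Theorem~\ref{thm:equiv}. Fix an inward field.

\begin{definition}
The flow is \emph{contracting at} $p\in\partial\Omega$ if for each $\eps>0$ there are a neighborhood $\mathcal U$ of $p$ and a constant $C$ such that every $x\in\mathcal U\cap\Omega$ admits $t\in(0,1]$ with
\begin{equation}\label{eq:E}
 k(x,\Phi_tx)\le C,\qquad\hk(\Phi_tx;d\Phi_tv)\le\eps\,\hk(x;v)\quad\text{for all }v\in\C^n.
\end{equation}
\end{definition}

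No bound on $t/\delta(x)$ is required. The proof of the criterion uses the following result of Masur and Schleimer, in the form given by Bowditch.

\begin{result}[{\cite[Proposition~3.1]{Bow14}}]\label{res:bowditch}
Suppose that to each pair of vertices $x,y$ of a connected graph there is assigned a connected subgraph $P(x,y)$ containing them. Suppose that, for some $h$, each $P(x,y)$ lies in the $h$-neighborhood of $P(x,z)\cup P(z,y)$ for every $z$, and has diameter at most $h$ when $d(x,y)\le1$. Then the graph is Gromov hyperbolic.
\end{result}

\begin{theorem}\label{thm:criterion}
If $(\Omega,k)$ is complete and the flow is contracting at every boundary point, then $(\Omega,k)$ is Gromov hyperbolic.
\end{theorem}
\begin{proof}
The space is a complete locally compact length space, so it is geodesic. By compactness of $\partial\Omega$, for each $\eps$ there is a compact $K_\eps\subset\Omega$ such that \eqref{eq:E} holds for all $x\notin K_\eps$, with a time $t(x)$ and a constant $C_\eps$. Let $A\ge1$ bound the $k$-diameter of $\Phi_1(\overline\Omega)$.

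We claim that for each $N$ there is $C_N$ with the following property. If $k(x,y)\le N$, then for some $t\in(0,1]$,
\begin{equation}\label{eq:merge}
 k(\Phi_tx,\Phi_ty)\le A,\qquad k(x,\Phi_sx)\le C_N\quad(0\le s\le t).
\end{equation}
Join $x$ to $y$ by a path $\gamma$ of $\hk$-length less than $N+1$, and put $\eps=1/(L(N+1))$. If $\gamma$ meets $K_\eps$, take $t=1$. Then $k(x,\Phi_1x)$ is bounded in terms of $N$. Otherwise take $t=\sup_{x'\in\gamma}t(x')$. At each $x'\in\gamma$ write $\Phi_t=\Phi_{t-t(x')}\circ\Phi_{t(x')}$. By \eqref{eq:E} and Lemma~\ref{lem:flow}(a), $\Phi_t\circ\gamma$ has length at most $L\eps(N+1)=1$. Choosing $x'\in\gamma$ with $t(x')\ge t/2$, we also get
\[
 k(x,\Phi_tx)\le(1+L)k(x,x')+k(x',\Phi_tx')\le(1+L)(N+1)+C_\eps+L.
\]
In both cases, for $s\le t$, comparison with $\Phi_{s+t}x$ gives $k(x,\Phi_sx)\le(1+L)k(x,\Phi_tx)+L$. The claim follows.

Let $\tau(x,y)$ be the least $t\in[0,1]$ with $k(\Phi_tx,\Phi_ty)\le A$. Let $P(x,y)$ consist of the orbits of $x$ and $y$ up to time $\tau(x,y)$ and a geodesic joining their ends. If $k(x,y)\le1$, then $\tau(x,y)=0$ and $P(x,y)$ has diameter at most one.

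Now take three points $x,y,z$, and put $T=\max\{\tau(x,z),\tau(z,y)\}$. If $s\le\tau(x,z)$, then $\Phi_sx\in P(x,z)$. If $\tau(x,z)<s\le T$, then $\Phi_sx$ is within $LA$ of $\Phi_sz\in P(z,y)$. Finally, $k(\Phi_Tx,\Phi_Ty)\le2LA$. Applying \eqref{eq:merge} to these two points shows that $k(\Phi_Tx,\Phi_sx)\le C_{2LA}$ for $T\le s\le\tau(x,y)$. The orbit of $y$ is treated in the same way. So $P(x,y)$ lies in a uniform neighborhood of $P(x,z)\cup P(z,y)$.

Result~\ref{res:bowditch} now applies to the graph with vertex set $\Omega$ in which points at distance at most one are adjacent. This graph is quasi-isometric to $(\Omega,k)$.
\end{proof}

\subsection{$\C$-convexifiable points}
For $x$ in a domain $D$ and a unit vector $v$, let $r_D(x;v)$ be the largest $r$ with $x+\D_rv\subset D$. We use two known facts.

\begin{result}[{\cite{APS04}, \cite[Proposition~1]{NPZ11}}]\label{res:npz}
A $\C$-convex domain $D$ is disjoint from its complex tangent hyperplane at each smooth boundary point, and $\kappa_D(x;v)\ge1/(4r_D(x;v))$ for unit vectors $v$.
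\end{result}

The next lemma supplies the hypotheses of Theorems~\ref{thm:type} and~\ref{thm:criterion}.

\begin{lemma}\label{lem:cconvex}
Suppose that $\Omega$ is $\C$-convexifiable at $p$. Then $|d\log\delta(v)|\le C\kappa(x;v)$ for $x$ near $p$. If moreover $p$ has finite type, then the flow of every inward field is contracting at $p$.
\end{lemma}
\begin{proof}
Work in coordinates in which $D=\mathcal U\cap\Omega$ is $\C$-convex. Near $p$ we have $\kappa\asymp\kappa_D$ by \eqref{eq:local}, and the quotient of $\delta$ by the boundary distance $\delta_D$ is smooth and positive up to the boundary. Let $|v|=1$ and $r=r_D(x;v)$. Let $\nu$ be the unit normal and $H$ the complex tangent hyperplane at the boundary point nearest to $x$. Since $x+\D_rv$ misses $H$,
\[
 r|\langle v,\nu\rangle|\le\delta_D(x).
\]
By Result~\ref{res:npz}, $|d\delta_D(v)|\le4\delta_D(x)\kappa_D(x;v)$. This is the first assertion. It also follows that
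\begin{equation}\label{eq:shallow}
 \delta_D(x+\zeta v)\le\dist(x+\zeta v,H)\le2\delta_D(x),\qquad|\zeta|<r.
\end{equation}

Let the type of $p$ be at most the integer $m$. Put $G(\zeta)=\rho(x+\zeta v)$ and $J(R)=\sum_{j=1}^m|\nabla^jG(0)|R^j$. By compactness, $J(R)\ge cR^m$ for $R\le1$, uniformly in $v$ and in $x$ near $p$. Taylor's formula and the equivalence of norms on polynomials of degree at most $m$ give
\[
 \max_{|\zeta|\le R}|G(\zeta)-G(0)|\asymp J(R),\qquad R\le R_*,
\]
for a fixed $R_*>0$. By \eqref{eq:shallow}, $J(\min\{r,R_*\})\le C\delta(x)$.

Fix $\Lambda\ge1$. For $x$ close enough to $p$ we conclude that $r\le C\delta(x)^{1/m}$ and that $|G|\le C\Lambda^m\delta(x)$ on $\D_{\Lambda r}$. Take $t=C'\Lambda^m\delta(x)$ with $C'$ large. By \eqref{eq:push}, the disc $\Phi_tx+\D_{\Lambda r}v$ lies in $D$. Therefore
\[
 \kappa(\Phi_tx;v)\le C\Lambda^{-1}\kappa(x;v),\qquad|v|\le C\delta(x)^{1/m}\kappa(x;v).
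\]
Both inequalities pass to $\hk$. Now \eqref{eq:error} and Lemma~\ref{lem:flow}(b) give \eqref{eq:E}, if $\Lambda$ is large and $x$ is close to $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
By Catlin's theorems, we need only compare (i) and (ii). In case (a), Lemma~\ref{lem:cconvex} and compactness give $|d\log\delta|\le C\kappa$ near $\partial\Omega$. Integration yields $k(o,x)\ge c\log(1/\delta(x))-C$. So $k$ is complete and $\lambda_\Omega>0$ everywhere. Theorem~\ref{thm:type} gives (i)$\Rightarrow$(ii). Lemma~\ref{lem:cconvex} and Theorem~\ref{thm:criterion} give (ii)$\Rightarrow$(i).

In case (b), one direction is Theorem~\ref{thm:type}. For the other, a smoothly bounded pseudoconvex domain of finite type and Levi corank at most one is Gromov hyperbolic \cite{Fia22,Zha22}; see also \cite[Corollary~1.2]{GW26}. It satisfies $\kappa(x;v)\ge c|\partial\rho(v)|/\delta(x)$ near the boundary, by Catlin \cite{Cat89} for $n=2$ and Cho \cite[Theorem~1]{Cho95} in general. Integration again gives $\lambda_\Omega>0$.
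\end{proof}

\part{A Gromov hyperbolic domain of infinite type}\label{part:example}

\section{The construction}\label{sec:construction}
In this section, we construct a smooth subharmonic function $\phi$ on $\D$ that is flat at the origin. The domain of Theorem~\ref{thm:example} is
\begin{equation}\label{eq:domain}
 \Omega=\{(z,W)\in\D\times\C^{n-1}:\log|W|+\phi(z)<0\}.
\end{equation}
Unless a dependence is indicated, the constants in this part are independent of the point and of the well under consideration. Radial functions are also written as functions of the radius.

\subsection{A flat background}
For small $r>0$ put
\[
 m(r)=\log\log\log\log(1/r),
\]
and let $b(r)$ be a positive solution of $rb'(r)=m(r)b(r)$, with $b(0)=0$. We only use radii so small that $m\ge1000$ and $|rm'|\le1$. For $\Gamma\ge1$,
\begin{equation}\label{eq:b}
 \Gamma^2\le\Gamma^{m(\Gamma r)}\le b(\Gamma r)/b(r)\le\Gamma^{m(r)}.
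\end{equation}
Since $m(r)\to\infty$ as $r\to0$, we have $b(r)=O(r^N)$ for every $N$. The derivatives of $b(|z|)$ of order $j$ are $O(b(|z|)|z|^{-2j})$, so this function is smooth and flat at $0$.

Choose a smooth increasing radial function $\phi_*$ on $\D$ which equals $b$ near $0$, equals $\mathrm{const}-\frac12\log(1-|z|^2)$ near $\partial\D$, and has $\Delta\phi_*>0$ for $z\ne0$. To do so, interpolate its derivative with respect to $\log|z|$ by a function with positive derivative.

The natural length scale of $b$ is $\ell(z)=|z|/m(|z|)$. It satisfies $|\nabla\ell|\le1/500$ and $|\nabla\log b|=1/\ell$. Since $\Delta b=(m^2+rm')b/r^2$, on the disc $B(z,10\ell(z))$ we have
\begin{equation}\label{eq:background}
 \phi_*\asymp b(z),\qquad|\nabla\phi_*|\asymp b(z)/\ell(z),\qquad\Delta\phi_*\asymp b(z)/\ell(z)^2.
\end{equation}

\subsection{The profile of a well}
For $0<\omega\le1/4$ and $\zeta\in\C$ put
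\[
 \varrho=\sqrt{|\zeta|^2+\omega^2},\qquad q(\zeta)=\frac1{\varrho^2(1+\log^2\varrho)}.
\]
Let $U\ge0$ be the smooth radial solution of $\Delta U=q$ with $U(0)=0$. Put $K=U(1)$ and
\begin{equation}\label{eq:M}
 M(r)=rU'(r)=\int_0^rq(t)\,t\,dt=\int_{\log\omega}^{\log\varrho}\frac{ds}{1+s^2}\le\pi.
\end{equation}
The mass $M$ is bounded, whereas the depth $K$ tends to infinity as $\omega\to0$. The next lemma lists the properties we need.

\begin{lemma}\label{lem:profile}
The following hold with constants independent of $\omega$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $q(r')\asymp q(r)$ if $r\le r'\le2r$ or $r,r'\le2\omega$. Also $q\ge c$ for $r\le1$, and $q\le C$ for $r\ge1/4$.
\item $M(2r)\le CM(r)$, $U(2r)\le CU(r)$ and $M(r)\le CU(r)$. Also $U(\omega)\asymp M(\omega)\asymp\omega^2q(\omega)$.
\item Let $\omega\le r\le1/2$, $Q=(1+\log^2r)^{-1}$ and $d=\min\{\log(1/r),1+\log(r/\omega)\}$. Then
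\[
 cr\le M(r)\le CQd,\qquad|\zeta|^2q(\zeta)\asymp Q\quad\text{if }\bigl|\log(|\zeta|/r)\bigr|\le d/2.
\]
\item $K\ge\log\log(1/\omega)$, and $\|U\|_{C^j(\overline\D)}\le C_j\omega^{-2j-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is read off from the definition. Part (b) follows from (a) by integration, and from $U(r)\ge M(r/2)\log2$.

In the range of $\zeta$ in (c) we have $|\zeta|\ge\omega/2$ and $r^{3/2}\le|\zeta|\le r^{1/2}$. This gives $|\zeta|^2q\asymp Q$. By (a), $M(r)\ge cr^2q(r)\ge c'Q\ge c''r$. At $|\zeta|=r$ we have $r\le\varrho\le\sqrt2\,r\le\sqrt r$, and \eqref{eq:M} gives
\[
 M(r)\le\min\Bigl\{\frac1{|\log\varrho|},\ \frac{\log(\varrho/\omega)}{1+\log^2\varrho}\Bigr\}\le CQd.
\]

For (d), put $S=\log(1/\omega)$. Then $M(e^s)\ge\arctan s+\arctan S$. Integration over $-S\le s\le0$ gives $K\ge\frac12\log(1+S^2)\ge\log S$. Finally, write $U=\widetilde U(|\zeta|^2)$ and $q=\widetilde q(|\zeta|^2)$. Then $\widetilde U'(\tau)=\frac14\int_0^1\widetilde q(\tau u)\,du$ and $|\widetilde q^{(j)}|\le C_j\omega^{-2j-2}$, which gives the derivative bounds.
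\end{proof}

Fix a smooth radial cutoff $0\le\chi\le1$, supported in $\D$ and equal to one on $\D_{1/2}$. The \emph{well} with parameter $\omega$ is
\[
 Y_\omega=\chi\,(U-K).
\]
It satisfies $Y_\omega(0)=-K\le Y_\omega\le0$. By \eqref{eq:M}, $Y_\omega$ and $\Delta Y_\omega$ are bounded on $\{|\zeta|\ge1/4\}$, uniformly in $\omega$.

\subsection{Placing the wells}
For a small $r_0>0$, choose a maximal set $\mathcal A\subset\{0<|z|\le r_0\}$ for which the discs $B(a,2\ell(a))$, $a\in\mathcal A$, are disjoint. By maximality and the Lipschitz bound on $\ell$,
\begin{equation}\label{eq:net}
 \dist(z,\mathcal A)<5\ell(z),\qquad0<|z|\le r_0.
\end{equation}
For a small constant $\eta>0$ put $\beta_a=\eta\,b(a)$ and $G_a=b(8|a|)$. By \eqref{eq:b}, $G_a/b(a)\to\infty$ as $a\to0$. The number $K$ depends continuously on $\omega$ and is unbounded. So, if $r_0$ is small, we can choose $\omega_a$ with $\beta_aK=G_a$. Define
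\[
 \phi(z)=\phi_*(z)+\sum_{a\in\mathcal A}\beta_aY_{\omega_a}\Bigl(\frac{z-a}{\ell(a)}\Bigr).
\]
We have $\Delta Y_\omega\ge-C$ uniformly in $\omega$. By \eqref{eq:background} we may therefore fix $\eta$, before choosing $r_0$, so that
\begin{equation}\label{eq:half}
 \Delta\phi\ge\tfrac12\Delta\phi_*\qquad\text{on }\D\setminus\{0\}.
\end{equation}

We record the size of $\phi$. In the coordinate $\zeta=(z-a)/\ell(a)$ of the well at $a$,
\begin{equation}\label{eq:inside}
 \Delta_\zeta\phi\asymp\beta_aq(\zeta),\qquad\phi-\phi(a)=\beta_a\bigl(U(\zeta)+O(|\zeta|)\bigr),\qquad|\zeta|\le1.
\end{equation}
If $z_0\ne0$ is small and lies in none of the discs $B(a,\ell(a)/2)$, then
\begin{equation}\label{eq:outside}
 |\phi(z_0)|\le Cb(z_0),\qquad\Delta\phi\asymp b(z_0)/\ell(z_0)^2\quad\text{on }B(z_0,\ell(z_0)/10).
\end{equation}
A well whose support meets $\overline\D_r$ has $|a|\le2r$. Hence, for small $r$,
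\begin{equation}\label{eq:size}
 \phi\le\phi_*,\qquad|\phi|\le b(16r)\quad\text{on }\overline\D_r.
\end{equation}

\begin{proposition}\label{prop:smooth}
The set $\Omega$ in \eqref{eq:domain} is a bounded pseudoconvex domain with $C^\infty$ boundary. It satisfies parts \textup{(b)} and \textup{(c)} of Theorem~\ref{thm:example} with $\Sigma=\{z=0,\ |W|=1\}$.
\end{proposition}
\begin{proof}
The sum defining $\phi$ is locally finite away from $0$. For small $a$, Lemma~\ref{lem:profile}(d), \eqref{eq:b} and the choice of $m$ give
\[
 \log\log(1/\omega_a)\le G_a/\beta_a\le8^{m(|a|)}/\eta\le\log\log(1/|a|).
\]
Thus $\omega_a\ge|a|$. Also $\ell(a)\ge|a|^2$. So the derivatives of order $j$ of the term indexed by $a$ are $O(b(a)|a|^{-4j-2})$, which is $O(|a|^N)$ for every $N$. The supports are disjoint, so $\phi$ is smooth on $\D$ and flat at $0$.

Near $|z|=1$ the domain coincides with an ellipsoid. Elsewhere $\log|W|+\phi(z)$ is a smooth plurisubharmonic defining function. By \eqref{eq:half}, its Levi form is positive on the complex tangent space except at $z=0$, where exactly the $z$-direction is null. The line $z\mapsto(z,W)$, $|W|=1$, has infinite order of contact at $z=0$.
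\end{proof}

\section{Analytic discs and the proof of Theorem~\ref{thm:example}}\label{sec:discs}
In this section, we verify the hypotheses of Theorem~\ref{thm:criterion} along $\Sigma$. Choose an inward field equal to $(0,-W)$ near $\Sigma$. Then $\Phi_t(z,W)=(z,e^{-t}W)$ near $\Sigma$ for small $t$.

Let $x=(z_0,W_0)\in\Omega$ be close to $\Sigma$. We write
\[
 [z,y]=(z,e^{-y}W_0/|W_0|),
\]
and call $y$ the \emph{height} and $y-\phi(z)$ the \emph{depth} of this point. The depth of $x$ is denoted by $h$, so that $\Phi_tx$ has depth $h+t$. All our upper bounds for $k$ come from two moves.
\begin{itemize}
\item[(V)] Two points over the same $z$, of depths $h_1$ and $h_2$, are at distance at most $\frac12|\log(h_1/h_2)|$. This is computed in the fiber, which is a ball.
\item[(H)] If $\phi<y$ on $B(z_1,R)$, then $k([z,y],[z',y])\le2$ for $z,z'\in B(z_1,3R/4)$. This is computed in a disc on which $W$ is constant.
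\end{itemize}

\subsection{Confining discs}
The lower bounds come from the following mean-value inequality.

\begin{lemma}\label{lem:mean}
Let $u$, $\psi$ be continuous on an open set $P\subset\C$, with $\psi$ and $u-\psi$ subharmonic. Let $(\xi,W):\D\to P\times\C^{n-1}$ be holomorphic, and suppose that $\log|W|+u\circ\xi$ is negative and equals $-h$ at $0$. Then the means of $\psi\circ\xi$ over circles about $0$ are at most $\psi(\xi(0))+h$. If $\psi\ge0$, then
\[
 \psi\circ\xi\le3\bigl(\psi(\xi(0))+h\bigr)\qquad\text{on }\D_{1/2}.
\]
\end{lemma}
\begin{proof}
The function $\psi\circ\xi$ lies below the superharmonic function $-\log|W|-(u-\psi)\circ\xi$, whose value at $0$ is $\psi(\xi(0))+h$. The last assertion follows because $\psi\circ\xi$ is subharmonic and the Poisson kernel is at most $3$ on $\D_{1/2}$.
\end{proof}

We write a disc centered at $x$ as $(z,W)$. Take $u=\phi$ and $\psi=\phi_*/2$, as \eqref{eq:half} allows. Since $15b(\sigma)<b(4\sigma)$, we get, for small $\sigma$,
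\begin{equation}\label{eq:trap}
 |z_0|\le\sigma,\quad h\le2b(\sigma)\quad\Longrightarrow\quad|z-z_0|\le5\sigma\text{ on }\D_{1/2}.
\end{equation}

Now fix $\Lambda\ge2$. Constants $c_\Lambda$ and $C_\Lambda$ may depend on it.

\begin{definition}
A \emph{chart of size $H\ge h$} at $x$ is a holomorphic map $F:\D\to\D$ with $F(0)=z_0$ and $F'(0)\ne0$, such that
\begin{itemize}
\item[(C1)] every disc centered at $x$ satisfies $z=F\circ\xi$ on $\D_{1/4}$, for a holomorphic $\xi$ with $\xi(0)=0$ and $|\xi|\le1/\Lambda$;
\item[(C2)] $|\phi\circ F-\Ree g|\le H$ for some holomorphic function $g$ on $\D$.
\end{itemize}
\end{definition}

A chart gives the contraction required in \eqref{eq:E}.

\begin{lemma}\label{lem:chart}
If $x$ has a chart of size $H$ and $t=12\Lambda^2H$ is small, then $\kappa(\Phi_tx;d\Phi_tv)\le4\Lambda^{-1}\kappa(x;v)$ for all $v$.
\end{lemma}
\begin{proof}
Use the local coordinates $(\xi,Z)$ given by $z=F(\xi)$ and $Z=e^{g(\xi)}W$. In them write $x=(0,Z_0)$ and $v=(\dot\xi,\dot Z)$; the flow is $Z\mapsto e^{-t}Z$. Let $\B$ be the unit ball of $\C^{n-1}$, and put $A=e^{-H}Z_0$ and $\dot A=e^{-H}\dot Z$.

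By (C1) and (C2), each disc centered at $x$ lifts on $\D_{1/4}$ to a map into $\overline\D_{1/\Lambda}\times e^H\B$. By (C2), the map $(\xi,Z)\mapsto(F(\xi),e^{-g(\xi)}Z)$ sends $\D\times e^{-H}\B$ into $\Omega$. With $s=e^{2H-t}$ we obtain
\[
 \kappa(x;v)\ge\tfrac14\max\{\Lambda|\dot\xi|,\kappa_\B(A;\dot A)\},\qquad
 \kappa(\Phi_tx;d\Phi_tv)\le\max\{|\dot\xi|,\kappa_\B(sA;s\dot A)\}.
\]
Since $h\le H$, we have $|A|\ge e^{-3H}$, so $1-|A|^2\le6H$. Also $1-|sA|^2\ge1-e^{-t}\ge t/2=6\Lambda^2H$. The formula
\[
 \kappa_\B(A;\dot A)^2=\frac{|\dot A|^2}{1-|A|^2}+\frac{|\langle\dot A,A\rangle|^2}{(1-|A|^2)^2}
\]
now gives $\kappa_\B(sA;s\dot A)\le\Lambda^{-1}\kappa_\B(A;\dot A)$.
\end{proof}

\subsection{Two sources of charts}
The first source applies where the Laplacian of $\phi$ is essentially constant, in a linear or a logarithmic coordinate.

\begin{lemma}\label{lem:regular}
Let $F_0(\xi)=z_0+\xi$, or $F_0(\xi)=a+(z_0-a)e^\xi$ with $a\ne z_0$. Suppose that $F_0(\D_R)\subset\D$ and $\Delta(\phi\circ F_0)\asymp\mu$ on $\D_R$. Suppose also that every disc centered at $x$ satisfies $z=F_0\circ\xi$ on $\D_{1/2}$, with $\xi$ holomorphic and $\xi(0)=0$. If $h\le c_\Lambda\mu R^2$, then $x$ has a chart of size $C_\Lambda h$.
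\end{lemma}
\begin{proof}
Let $\Psi(\xi)=|\xi|^2$ for $|\xi|\le1$, and $\Psi(\xi)=1+2\log|\xi|$ otherwise. Apply Lemma~\ref{lem:mean} on $\D_{1/2}$, with $P=F_0^{-1}(\D)$, $u=\phi\circ F_0$ and $\psi=c\mu R^2\Psi(\xi/R)$. On $\D_{1/4}$ we get $\Psi(\xi/R)\le Ch/(\mu R^2)<1$, and hence $|\xi|\le R_1:=C'\sqrt{h/\mu}$. If $c_\Lambda$ is small, then $\Lambda R_1\le R/2$, and $F(\xi)=F_0(\Lambda R_1\xi)$ satisfies (C1). The Laplacian of $\phi\circ F$ lies between $0$ and $C\Lambda^2h$. So this function differs by at most $C\Lambda^2h$ from the harmonic extension of its boundary values. This is (C2).
\end{proof}

The second source uses the wells as shortcuts. By \eqref{eq:background}, fix $C_*\ge2$ such that $\phi_*<C_*b(z)$ on $B(z,10\ell(z))$ for all small $z\ne0$.

\begin{lemma}\label{lem:shortcut}
Let $y=b(\sigma)>0$ satisfy $y\ge C_*b(z_0)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\Gamma\ge1$ and $\Gamma\sigma$ is small, then $k([z_0,y],[z_0,b(\Gamma\sigma)])\le C(1+\log\Gamma)$.
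\item If $y\ge h$ and $\Lambda\sigma$ is small, then $x$ has a chart of size $H=b(96\Lambda\sigma)$, and
\[
 k(x,\Phi_Hx)\le k(x,[z_0,y])+C_\Lambda.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $|z_0|\le\sigma$. By iteration, it suffices to prove (a) for $\Gamma\le2$. Put $y'=b(\Gamma\sigma)$. If $|z_0|\ge\sigma/2$, let $B=B(z_0,10\ell(z_0))$, and use \eqref{eq:net} to choose $a\in\mathcal A$ near $z_0$. Otherwise let $B=\D_\sigma$, and choose $a$ near the point $\sigma/2$. In both cases $\phi<y$ on $B$, the move (H) in $B$ applies to $z_0$ and $a$, and $|a|\ge\sigma/4$.

It follows that $y\le y'\le G_a$. Since $\phi(a)=b(a)-G_a$, the points $[a,y]$ and $[a,y']$ both have depth in $[G_a/2,2G_a]$. By (H), (V) and (H), the route
\[
 [z_0,y]\longrightarrow[a,y]\longrightarrow[a,y']\longrightarrow[z_0,y']
\]
has length at most $5$. This proves (a).

For (b), take $F(\xi)=z_0+5\Lambda\sigma\xi$ and $g=0$. Then (C1) follows from \eqref{eq:trap} and (C2) from \eqref{eq:size}. Since $|\phi(z_0)|\le b(16\sigma)\le H/2$, both $[z_0,H]$ and $\Phi_Hx$ have depth in $[H/2,2H]$. Now apply (a) and (V).
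\end{proof}

\subsection{Every point has a chart within reach}
We can now prove the main estimate of this part.

\begin{proposition}\label{prop:main}
Every $x$ sufficiently close to $\Sigma$ has a chart of some size $H=H(x)$ with $k(x,\Phi_Hx)\le C_\Lambda$. Moreover, $H(x)\to0$ as $x\to\Sigma$.
\end{proposition}
\begin{proof}
When the chart comes from Lemma~\ref{lem:regular}, the distance bound follows from (V).

\emph{Case 1. The point $z_0$ lies in none of the discs $B(a,\ell(a)/2)$.}
If $h\le c_\Lambda b(z_0)$, then by \eqref{eq:outside}, Lemma~\ref{lem:regular} applies with the affine $F_0$ and $R=\ell(z_0)/10$. Suppose that $h>c_\Lambda b(z_0)$, as is the case when $z_0=0$. Put $y=C(h+b(z_0))$, with $C\ge C_*$ so large that $|\phi(z_0)|\le y/2$. The depth of $[z_0,y]$ is comparable to $h$, with constants depending on $\Lambda$. So (V) and Lemma~\ref{lem:shortcut}(b) apply.

\smallskip
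In the remaining cases $z_0=a+\ell(a)\zeta_0$ with $a\in\mathcal A$ and $|\zeta_0|<1/2$. We use the coordinate $\zeta$ of this well and write
\[
 \beta=\beta_a,\qquad\omega=\omega_a,\qquad r=\max\{|\zeta_0|,\omega\},\qquad M=M(r).
\]
For $0<s\le1$, let $U_s$ equal $U$ for $|\zeta|\le s$ and $U(s)+M(s)\log(|\zeta|/s)$ elsewhere. Its Laplacian is $q$ on $\D_s$ and zero outside. By \eqref{eq:inside} there is $c_1>0$ such that $\psi=c_1\beta U_s$ is admissible in Lemma~\ref{lem:mean}, with $u=\phi$, for every such $s$.

\emph{Case 2. $h\le c_\Lambda\beta M$.}
If $|\zeta_0|<\omega$, apply Lemma~\ref{lem:regular} with the affine $F_0$ and $R=\omega\ell(a)$. Here $\mu R^2\asymp\beta M$, by \eqref{eq:inside} and Lemma~\ref{lem:profile}(a),(b).

Suppose that $|\zeta_0|=r$. Since $U$ is convex in $\log|\zeta|$, we have $U_r\ge U(r)+M\log(|\zeta|/r)$ everywhere. By Lemma~\ref{lem:mean}, along any disc centered at $x$ the circular means of $\log(|\zeta|/r)$ are at most $h/(c_1\beta M)$. This is less than $\log2$ if $c_\Lambda$ is small. By Jensen's formula, $\zeta$ has no zero on $\D_{1/2}$, so $\zeta=\zeta_0e^\xi$ there. Apply Lemma~\ref{lem:regular} with the exponential $F_0$. By \eqref{eq:inside} and Lemma~\ref{lem:profile}(c), we may take $R=d/2$ and $\mu=\beta Q$. Since $d\ge\log2$, we have $\mu R^2\ge c\beta M$, as required.

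\emph{Case 3. $h>c_\Lambda\beta M$.}
By \eqref{eq:inside} and Lemma~\ref{lem:profile}(b),(c), there is $C_1$ such that
\[
 |\phi(z_0)-\phi(a)-\beta U(r)|\le C_1\beta M,\qquad
 \phi-\phi(a)\le\beta(U(r)+C_1M)\quad\text{for }|\zeta|\le2r.
\]
Put $H_0=h+\beta(U(r)+C_1M)$. The point $[z_0,\phi(a)+H_0]$ has depth between $h$ and $h+2C_1\beta M$, so by (V) it is within $C_\Lambda$ of $x$. From it, move by (H) to the center $a$, where the depth is $H_0$. Then move by (V) to depth $\Gamma H_0$, and return by (H). This gives
\begin{equation}\label{eq:tip}
 k\bigl(x,[z_0,\phi(a)+\Gamma H_0]\bigr)\le C_\Lambda+\tfrac12\log\Gamma,\qquad\Gamma\ge1.
\end{equation}
Lemma~\ref{lem:mean} with $\psi=c_1\beta U_1$ gives $C_2\ge1$ such that every disc centered at $x$ satisfies
\begin{equation}\label{eq:welltrap}
 \beta U_1(\zeta)\le C_2H_0\qquad\text{on }\D_{1/2}.
\end{equation}

Suppose first that $C_2H_0\le\beta U(1/(3\Lambda))$. Define $r'$ by $\beta U(r')=C_2H_0$, so that $r\le r'\le1/(3\Lambda)$. By \eqref{eq:welltrap}, $|\zeta-\zeta_0|\le2r'$ on $\D_{1/2}$. Hence the map $F$ given by $\zeta=\zeta_0+2\Lambda r'\xi$ satisfies (C1). Its image lies in $\{|\zeta|\le3\Lambda r'\}$. There, \eqref{eq:inside} and Lemma~\ref{lem:profile}(b),(c) give
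\[
 |\phi-\phi(a)|\le\beta\bigl(U(3\Lambda r')+C\Lambda r'\bigr)\le C_\Lambda\beta U(r')\le\Gamma H_0,
\]
where $\Gamma\ge2$ depends only on $\Lambda$. So $F$ is a chart of size $H=\Gamma H_0$, with $g=\phi(a)$. Since $|\phi(z_0)-\phi(a)|\le H_0$, both $[z_0,\phi(a)+H]$ and $\Phi_Hx$ have depth in $[H/2,2H]$. The distance bound follows from \eqref{eq:tip} and (V).

Suppose instead that $C_2H_0>\beta U(1/(3\Lambda))$. The doubling property of $U$ gives $G_a=\beta U(1)\le C_\Lambda H_0$. Choose $\Gamma\ge2$, depending only on $\Lambda$, with $\Gamma H_0\ge2G_a$. Put $y=\phi(a)+\Gamma H_0$. Since $\phi(a)\ge-G_a$, for small $a$ we have
\[
 y\ge\Gamma H_0/2\ge\max\{G_a,H_0\}\ge\max\{C_*b(z_0),h\}.
\]
Now \eqref{eq:tip} and Lemma~\ref{lem:shortcut}(b) apply.

Finally, as $x\to\Sigma$, the quantities $h$, $b(z_0)$, $G_a$ and $H_0\le h+CG_a$ tend to zero. Therefore $H\to0$ in every case, and the smallness hypotheses of Lemma~\ref{lem:shortcut} are met.
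\end{proof}

\subsection{Completeness and conclusion}
It remains to show that the shortcuts do not bring $\Sigma$ within finite distance.

\begin{lemma}\label{lem:complete}
The space $(\Omega,k)$ is complete.
\end{lemma}
\begin{proof}
A divergent Cauchy sequence would give a path of finite length which, by \eqref{eq:basic}, converges to a boundary point $p$. If $p\notin\Sigma$, then $p$ is strongly pseudoconvex, and the first assertion of Lemma~\ref{lem:cconvex} excludes such a path.

For $x=[z_0,y]$ near $\Sigma$ put
\[
 \sigma(x)=\max\{32|z_0|,\ b^{-1}(\max\{y,0\})\}.
\]
This function is positive and locally Lipschitz on $\Omega$ near $\Sigma$, and it tends to zero at $\Sigma$. By \eqref{eq:size}, $|\phi|\le b(\sigma)$ on $\overline\D_{\sigma/16}$, so $h\le2b(\sigma)$. By \eqref{eq:trap} and the Schwarz lemma, each disc centered at $x$ has $|z'(0)|\le10\sigma$ and satisfies $|z|\le\sigma/16$ on $\D_{1/320}$. Hence $|W|<e^{b(\sigma)}$ on $\D_{1/320}$.

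Where $\sigma=32|z_0|$, this gives $|d\log|z||\le320\kappa$. Where $b(\sigma)=y$, we have $|W_0|=e^{-y}$, and the Schwarz--Pick lemma gives $|dy|\le Cy\kappa$. Then $|d\log b^{-1}(y)|\le C\kappa$, because $m\ge1$. So along any path near $\Sigma$, the variation of $\log\sigma$ is at most a constant times the length. No path of finite length can tend to $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Proposition~\ref{prop:smooth} gives (b) and (c), and Lemma~\ref{lem:complete} gives completeness. At boundary points outside $\Sigma$, the flow is contracting by Lemma~\ref{lem:cconvex}.

Given $\eps>0$, choose $\Lambda\ge\max\{2,4/\eps\}$. For $x$ near $\Sigma$, take $H$ from Proposition~\ref{prop:main} and put $t=12\Lambda^2H$. By (V),
\[
 k(x,\Phi_tx)\le C_\Lambda+\tfrac12\log(12\Lambda^2).
\]
Lemma~\ref{lem:chart} gives the second inequality in \eqref{eq:E}. So the flow is also contracting along $\Sigma$, and $(\Omega,k)$ is Gromov hyperbolic by Theorem~\ref{thm:criterion}. The absence of subelliptic estimates follows from (c) and \cite{Cat83}.
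\end{proof}

\begin{remark}
The failure of logarithmic growth can be seen directly. Lemma~\ref{lem:shortcut}(a) gives $k(o,[0,b(\sigma)])\le C\log(1/\sigma)$, while $\log(1/b(\sigma))/\log(1/\sigma)\to\infty$. Thus $\lambda_\Omega=0$ on $\Sigma$, as Theorem~\ref{thm:type} requires.
\end{remark}

\end{document}
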